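# Recursive renormalisation and the large $N$ limit of the $O(N)$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Langevin dynamic of the $O(N)$ linear sigma model converges to its mean-field limit at rate $N^{-1/2}$, on every bounded time interval and in the whole subcritical regime. This includes space-time white noise in dimension three. The proof rests on a flow equation for renormalised trees, which gives stochastic estimates and global a priori bounds independent of $N$.

**Contents.** 1. Introduction. 2. Trees and recursive formulation. 3. Renormalised models. 4. Link with the equation. 5. Link with the mean-field equation. 6. Examples. A. Expansion of test functions.

## 1 Introduction

Singular stochastic PDEs can be solved throughout their subcritical regime by regularity structures [Hai14, BHZ19] or by flow equations [Duc21]. These theories accept any finite number of components, but give no useful control as this number grows. The basic example where such control is needed is the $O(N)$ linear sigma model on $\mathbb T^d$:
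$$L\Phi=-(|\Phi|^2-c)\Phi+\xi,\qquad L=\partial_t-\Delta+1,\qquad |x|^2=\frac1N\sum_{i=1}^Nx_i^2. \tag{1.1}$$
We write $H_N$ for $\mathbb R^N$ with this norm. The noise is $\xi=L^{-\beta}\eta$, where the components of $\eta$ are independent space-time white noises. We assume
$$\beta\ge0,\qquad \alpha_*:=1+2\beta-d/2\in(-1,0].$$
The number $\alpha_*$ is the regularity of the stationary free field $Z=L^{-1}\xi$, and $\alpha_*>-1$ is the subcriticality condition. White noise gives $\alpha_*=0$ for $d=2$ and $\alpha_*=-1/2$ for $d=3$. For $d=4$ one approaches criticality as $\beta\downarrow0$.

For large $N$, one expects that $|\Phi|^2$ can be replaced by its expectation. This leads to the mean-field equation
$$L\Psi=-\big(\mathbb E|\Psi|^2-\mathbb E|Z|^2+a\big)\Psi+\xi,\qquad a\in\mathbb R. \tag{1.2}$$
Shen, Smith, Zhu and Zhu [SSZZ22] proved the convergence of (1.1) to (1.2) for white noise in $d=2$. For $d=3$, Shen, Zhu and Zhu [SZZ22] proved that the invariant measures converge to the free field when the mass is large or the coupling is small. Further equilibrium results in two dimensions are in [Kup80, SZZ23, DS26]. As far as we know, convergence of the dynamic has not been proved for white noise in $d=3$, nor anywhere closer to criticality.

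We prove it for every $\alpha_*>-1$. Both equations start from $Z(0)+u_0$, with $u_0$ smooth and deterministic. For every time horizon, every $a$ and every $\alpha<\alpha_*$, Theorems 4.1 and 5.1 give
$$\sup_N\mathbb E\|\Phi-Z\|_{\mathcal C^\alpha}^p<\infty,\qquad \|\Phi-\Psi\|_{\mathcal C^\alpha}=O_{\mathbb P}(N^{-1/2}).$$
No smallness is assumed, and both estimates are uniform in the ultraviolet cut-off. We do not treat invariant measures or times growing with $N$.

We define the model using Bruned's recursive description of renormalisation [Bru18]:
$$\Pi=\Pi^\circ R .$$
The preparation map $R$ subtracts divergences at the root of a tree only. The multiplicative map $\Pi^\circ$ carries this operation into the branches. We let $R$ take values in Hilbert spaces of tensors attached to the trees, for which grafting has norm at most one. The recursion then never produces a factor depending on $N$. Wick's formula shows that all relevant second moments are polynomials in $1/N$ of bounded degree. Interpolating these polynomials turns an elementary law of large numbers at fixed cut-off into a rate that is uniform in the cut-off.

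Several other ideas are borrowed. The scale-dependent nonlinearity and its remainder are due to Duch [Duc21], and were related to preparation maps in [BM25]. The a priori bound adapts the maximum principle arguments of [CMW23, DGR23, CG25]. Gaining from finite range of dependence at each scale is familiar in homogenisation [AKM19]. Interpolation in $1/N$ is inspired by the polynomial method for random matrices [CGTV24].

Section 2 introduces the trees and the recursion. Section 3 chooses the counterterms and proves the stochastic estimates. Section 4 solves (1.1) uniformly in $N$, and Section 5 proves the large $N$ limit. Section 6 gives examples. The appendix contains a lemma on test functions used throughout.

## 2 Trees and recursive formulation

### 2.1 Notation

We write $z=(t,x)$, $|z|=\max(|t|^{1/2},|x|)$ and $\mathfrak s=d+2$. In the length $|k|$ of a multiindex, time counts twice. Functions on $\mathbb T^d$ are viewed as periodic functions on $\mathbb R^d$. We fix $T>0$ and set $\Lambda=[0,\infty)\times\mathbb R^d$.

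For $\mu\in(0,1]$ and a Banach-valued function of one or several variables, let
$$\|\varphi\|_\mu=\max_k\mu^{|k|}\sup|\partial^k\varphi|,$$
where $k$ runs over derivatives of ordinary order at most $r$. The integer $r$ will be increased finitely many times. Let $\mathcal B_\mu$ be the set of scalar functions with $\|\varphi\|_\mu\le1$ that vanish unless their first variable lies in some ball of radius $\mu$.

For a function $\phi$ on $[0,T]\times\mathbb T^d$, the norm $\|\phi\|_{\mu,t}$ is taken over times in $[0,t]$. For a Hilbert-valued distribution $Y$ supported in $\Lambda$, set
$$[Y]_{\mu,t}=\mu^{-\mathfrak s}\sup\{|Y(\varphi)|:\ \varphi\in\mathcal B_\mu\text{ supported at times}\le t\}.$$
We drop $t$ when $t=T$, and put $\|Y\|_{\mathcal C^\alpha}=\sup_\mu\mu^{-\alpha}[Y]_\mu$. Here functions are extended by zero to negative times. For distributions in several variables, $[Y]_\mu$ is defined in the same way, with the first variable restricted to a fixed, sufficiently large time interval.

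Implicit constants never depend on $N$, on the cut-off $\varepsilon$, or on the Hilbert space. They depend on $u_0$ only through a bound on its $C^{k_*}(\mathbb T^d;H_N)$ norm, where $k_*=k_*(d,\beta,\alpha)$.

Let $G$ be the kernel of $L^{-1}$. Fix a smooth function $0\le\chi\le1$, even in $x$, supported in the unit ball and equal to one on the ball of radius $1/2$. For a kernel $K$, set
$$K^\mu(t,x)=K(t,x)\chi(t/\mu^2,x/\mu).$$
A dot denotes $\mu\partial_\mu$. The kernel $\dot G^\mu$ is smooth, vanishes for $t\le0$, and satisfies $\|\dot G^\mu\|_\mu\lesssim\mu^{-d}$ for every $r$.

### 2.2 Decorated trees

A tree is an ordered triple $\tau=[\tau_1,\tau_2,\tau_3]$. Each entry is a *leaf* $\Xi$, a *leg* $\square$, or a tree. The bracket represents the product $-\langle x_1,x_2\rangle x_3$. If $\tau$ has $n$ vertices, $m$ leaves and $q$ legs, then $m+q=2n+1$. The bare vertex is $\mathsf V=[\square,\square,\square]$.

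For $\alpha<\alpha_*$, put $\delta=2+2\alpha$ and define the degree
$$|\tau|=2(n-1)+m\alpha=(n-1)\delta+(3-q)\alpha. \tag{2.1}$$
It suffices to treat $\alpha$ in a small interval $(\alpha_0,\alpha_*)$ with $\alpha_0>-1$. We choose $\alpha_0$ so that $3\alpha>-\mathfrak s/2$ and $2/\delta\notin\mathbb N$ on this interval. This is possible because $3\alpha_*\ge-3/2$ for $d\le3$, and $3\alpha_*>-3\ge-\mathfrak s/2$ for $d\ge4$. Set $n_0=\lfloor2/\delta\rfloor$, and fix $n_*$ with $n_*\delta\ge3$ on the whole interval.

A tree is *divergent* if $q=1$ and $n\le n_0$. From (2.1) we read off two facts.

- Every tree satisfies $|\tau|\ge3\alpha>-\mathfrak s/2$.
- If $m$ is even and $\tau\ne\mathsf V$, then $-2<|\tau|<0$ when $\tau$ is divergent, and $|\tau|>0$ otherwise.

The vector indices follow *strands*. At each vertex, the strand coming from below continues into the third entry, and the first two entries are joined to each other. The strands pair up the root, the legs and the leaves. Label the root by $0$ and the legs by $1,\dots,q$. Let $O_\tau\subset\{0,\dots,q\}$ be the set of labels paired with a leaf.

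**Definition 2.1.** Given a real Hilbert space $H$, let $E_\tau$ be the space of multilinear maps $A:H^q\to H$ of the form
$$\langle x_0,A(x_1,\dots,x_q)\rangle=\Big\langle S,\bigotimes_{j\in O_\tau}x_j\Big\rangle\prod_{\{i,j\}\text{ paired}}\langle x_i,x_j\rangle,\qquad S\in H^{\otimes O_\tau}.$$
It is a Hilbert space for $\|A\|=\|S\|$, the Hilbert tensor norm. We set $E_\Xi=H$.

Write $\sigma\circ_j\tau'$ for the grafting of a tree or a leaf $\tau'$ onto the $j$th leg of $\sigma$. We use the same symbol for the composition of multilinear maps.

**Lemma 2.2.** One has $|A(x_1,\dots,x_q)|\le\|A\|\prod_j|x_j|$. If $A\in E_\sigma$ and $A'\in E_{\tau'}$, then $A\circ_jA'\in E_{\sigma\circ_j\tau'}$ and
$$\|A\circ_jA'\|\le\|A\|\,\|A'\|.$$

*Proof.* The first bound is the Cauchy–Schwarz inequality. Grafting joins the strand ending at leg $j$ to the root strand of $\tau'$. If both strands end at leaves, the new tensor is the contraction of $S$ and $S'$ along one index, and Cauchy–Schwarz applies again. Otherwise, it is $S\otimes S'$ with at most one index relabelled. ∎

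A divergent tree is *straight* if its root and its leg lie on the same strand, and *crossed* otherwise. For $H=H_N$, the norm of $\mathrm{Id}$ in $E_\sigma$ is $1$ in the first case and $\sqrt N$ in the second.

### 2.3 A recursive formulation

An *input* consists of:

- a Hilbert space $H$ and a smooth $H$-valued function $Z$;
- smooth functions $Z^\mu$, of class $C^1$ in $\mu\in(0,1]$, which tend to zero locally uniformly as $\mu\to0$;
- real numbers $c_\sigma$, indexed by divergent trees, with $c_\sigma\mathrm{Id}\in E_\sigma$.

Set $\ell_{\mathsf V}(x_1,x_2,x_3)=-\langle x_1,x_2\rangle x_3$. Set $\ell_\sigma=c_\sigma\mathrm{Id}$ for divergent $\sigma$, and $\ell_\sigma=0$ for all other trees. The preparation map is
$$R\tau=\sum_{\tau=\sigma(\tau_1,\dots,\tau_k)}\ell_\sigma\otimes(\tau_1,\dots,\tau_k).$$
The sum runs over all ways of obtaining $\tau$ by inserting trees, leaves or legs into the legs of a tree $\sigma$. The term $\sigma=\mathsf V$ is the unrenormalised product.

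The *model* at scale $\mu$ assigns to $\tau$ an $E_\tau$-valued measure $\Pi_\tau^\mu$, with one variable $z_v\in\Lambda$ for each vertex. The first variable $z_\rho$ is that of the root. On $\varphi=\bigotimes_v\varphi_v$, it is defined by $\Pi=\Pi^\circ R$, that is,
$$\Pi^\mu_\tau(\varphi)=\sum_{\tau=\sigma(\tau_1,\dots,\tau_k)}\int_\Lambda\prod_{v\in\sigma}\varphi_v(z)\ \ell_\sigma\big(\Pi^\circ_{\tau_1}(z),\dots,\Pi^\circ_{\tau_k}(z)\big)\,dz. \tag{2.2}$$
Here $\Pi^\circ_\square=\mathrm{Id}$ and $\Pi^\circ_\Xi(z)=Z^\mu(z)$. For a tree $\tau'$ with root $\rho'$,
$$\Pi^\circ_{\tau'}(z)=\Pi^\mu_{\tau'}\Big(G^\mu(z-z_{\rho'})\bigotimes_{v\in\tau'}\varphi_v\Big).$$

Unfolding (2.2) gives a sum over the partitions of $\tau$ into *blocks*, each of which is a leaf, a bare vertex or a divergent tree. The variables within a block coincide. Each edge joining vertices of different blocks carries $G^\mu$. Hence $\Pi^\mu_\tau$ is supported where all variables lie within $n\mu$ of $z_\rho$, and not later than $z_\rho$.

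Every partition with more than one block contains a factor $G^\mu$ or $Z^\mu$. So, as $\mu\to0$, the measure $\Pi_\tau^\mu$ tends to $\ell_\tau$ times Lebesgue measure on the diagonal.

The next proposition expresses the compatibility of $R$ with cuts. Cutting an edge $e$ that joins a vertex $v$ to a subtree or a leaf $\tau'$ gives $\tau=\sigma\circ_j\tau'$.

**Proposition 2.3.** One has $\dot\Pi_\tau^\mu=\sum_eB^\mu_{\tau,e}$, where
$$B^\mu_{\tau,e}=\begin{cases}\Pi^\mu_\sigma\circ_j\dot Z^\mu(z_v)&\text{if }\tau'=\Xi,\\[2pt] \dot G^\mu(z_v-z_{\rho'})\ \Pi^\mu_\sigma\circ_j\Pi^\mu_{\tau'}&\text{otherwise.}\end{cases}$$

*Proof.* The maps $\ell_\sigma$ do not depend on $\mu$, so the derivative falls on an edge between two blocks. The partitions of $\tau$ in which $e$ is such an edge correspond bijectively to pairs of partitions of $\sigma$ and $\tau'$. ∎

Let $\Pi^\mu_\tau[\phi]$ be the $H$-valued distribution in $z_\rho$ obtained by inserting $\phi(z_v)$ into each leg attached to $v$, and integrating out the other variables. Define
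$$\mathcal F^\mu[\phi]=\sum_{n(\tau)\le n_*}\Pi^\mu_\tau[\phi],\qquad \mathcal H^\mu[\phi]=\sum_{\substack{n(\sigma),\,n(\tau')\le n_*\\ n(\sigma)+n(\tau')>n_*}}D\Pi_\sigma^\mu[\phi]\,\dot G^\mu\Pi^\mu_{\tau'}[\phi],$$
where kernels act by convolution. Note that $\mathcal H^\mu[\phi]$ is a sum of terms $B^\mu_{\tau,e}[\phi]$ with $n(\tau)>n_*$. Proposition 2.3 gives
$$\dot{\mathcal F}^\mu[\phi]=D\mathcal F^\mu[\phi]\big(\dot Z^\mu+\dot G^\mu\mathcal F^\mu[\phi]\big)-\mathcal H^\mu[\phi]. \tag{2.3}$$
At $\mu=0$ we recover the renormalised nonlinearity:
$$\mathcal F^0[\phi]=\mathbf 1_\Lambda\,(c-|\phi|^2)\phi,\qquad c=\sum_\sigma c_\sigma.$$

Given $u_0$, put $h^\mu=Z-Z^\mu+e^{t(\Delta-1)}u_0$. The *size* of the input is
$$\mathcal K=1+\sup_\mu\Big(\mu^{-\alpha}\|h^\mu\|_\mu+\sum_{n(\tau)\le n_*}\mu^{-|\tau|}[\Pi^\mu_\tau]_\mu\Big).$$
The *distance* between two inputs is the same supremum, applied to the differences of $h$ and $\Pi$.

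## 3 Renormalised models

We now take $H=H_N$. We choose the counterterms, describe their dependence on $N$, and bound the size of the resulting input.

### 3.1 The counterterms

Let $\varrho$ be a smooth, compactly supported mollifier of integral one, even in $x$. For $\varepsilon\le1$, let $\varrho_\varepsilon$ be its parabolic rescaling. Then $Z_\varepsilon=\varrho_\varepsilon*Z=Q_\varepsilon*\eta$, where $Q_\varepsilon=\varrho_\varepsilon*Q$ and $Q=t^\beta G/\Gamma(1+\beta)$. We take $Z^\mu=Q_\varepsilon^\mu*\eta$. This field only depends on the noise within distance $\mu$.

By [Hai14, Lemma 10.17], for $\kappa\in[0,1]$ and bounded $z$,
$$|\partial^kQ_\varepsilon(z)|\lesssim|z|^{2\beta-d-|k|},\qquad |\partial^k(Q_\varepsilon-Q)(z)|\lesssim\varepsilon^\kappa|z|^{2\beta-d-|k|-\kappa}.$$
Consequently,
$$\|\partial^k\dot Z^\mu(z)\|_{L^p(\Omega;H_N)}\lesssim\mu^{\alpha_*-|k|}. \tag{3.1}$$
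For the difference between two cut-offs $\varepsilon'\le\varepsilon$, this bound gains a factor $(\varepsilon/\mu)^\kappa$.

We often use hypercontractivity [Jan97]: all $L^p$ norms of a Gaussian polynomial of bounded degree are equivalent. By Minkowski's inequality, this holds for Hilbert-valued polynomials with the same constants.

Let $\bar\Pi$ be defined by (2.2) with $\Lambda$ replaced by $\mathbb R^{1+d}$. For divergent $\sigma$, the marginal of $\mathbb E\bar\Pi^1_\sigma$ in the root variable is invariant under translations and under $O(N)$. It is therefore a multiple of $\mathrm{Id}\,dz$. By induction on $n+m$, we choose $c_\sigma$ so that this marginal vanishes.

We then make one finite adjustment. Let $\sigma_1=[\Xi,\Xi,\square]$ and $\sigma_{j+1}=[\Xi,\Xi,\sigma_j]$. We add to $c_{\sigma_{n_0}}$ the constant
$$b_\varepsilon=\mathbb E|Z_\varepsilon|^2-\mathbb E|Z^1|^2-a.$$
The kernel bounds give $|b_\varepsilon|\lesssim1$ and $|b_\varepsilon-b_{\varepsilon'}|\lesssim\varepsilon^\kappa$. No other divergent tree contains $\sigma_{n_0}$ as a block, so the other conditions remain valid. We write $c_{\varepsilon,N}=\sum_\sigma c_\sigma$.

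**Proposition 3.1.** Each $c_\sigma$ is a polynomial in $1/N$, of degree bounded independently of $\varepsilon$. Its constant term vanishes if $\sigma$ is crossed. The constant term of $c_{\varepsilon,N}$ is $\mathbb E|Z_\varepsilon|^2-a$.

*Proof.* Fix $\varepsilon$, ignore the adjustment, and argue by induction. We have $c_\sigma\mathrm{Id}=-\mathbb EA_\sigma$, where $A_\sigma$ is the density of the root marginal of the partitions with more than one block. By Wick's formula, $c_\sigma$ is a Laurent polynomial in $N$ of bounded degree.

Lemma 2.2 and the induction hypothesis bound $\|A_\sigma\|_{L^2}$ uniformly in $N$. So $c_\sigma=O(1)$ for straight trees and $c_\sigma=O(N^{-1/2})$ for crossed trees. This proves the first two claims.

Clearly $c_{\sigma_1}=\mathbb E|Z^1|^2$. Let $\sigma$ be straight with $n\ge2$. By induction, as $N\to\infty$, only partitions into leaves, bare vertices and copies of $\sigma_1$ survive. Choose a vertex $v$ with no vertex above it. The only leg of $\sigma$ lies on the root strand, so the first two entries of $v$ are leaves.

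Group the surviving partitions in pairs, according to whether $v$ forms a block with these two leaves. Each pair contains the factor $\mathbb E|Z^1|^2-|Z^1(z_v)|^2$, which tends to zero in every $L^p$. Hence $c_\sigma\to0$. Adding $b_\varepsilon$ gives the last claim. ∎

### 3.2 Estimates independent of $N$

**Proposition 3.2.** For every tree $\tau$ and every $p<\infty$, there is $r$ such that, for all $\mu\le1$ and $\varphi\in\mathcal B_\mu$,
$$\|\Pi^\mu_\tau(\varphi)\|_{L^p(\Omega;E_\tau)}+\|B^\mu_{\tau,e}(\varphi)\|_{L^p(\Omega;E_\tau)}\lesssim\mu^{\mathfrak s+|\tau|}.$$
For the difference between two cut-offs $\varepsilon'\le\varepsilon$, possibly with different mollifiers, the bound gains a factor $\varepsilon^{\alpha_*-\alpha}$.

*Proof.* We proceed by induction on $n+m$, and prove the bounds for $\bar\Pi$ at the same time. The case $\tau=\mathsf V$ is clear, and it suffices to take $p=2$.

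*Products.* Suppose that $e$ joins two vertices. By Lemma A.1, expand $\varphi\,\dot G^\mu(z_v-z_{\rho'})$ into products of test functions. Lemma 2.2, Hölder's inequality and the induction hypothesis bound $B^\mu_{\tau,e}(\varphi)$ by
$$\mu^{-d}\,\mu^{\mathfrak s+|\sigma|}\,\mu^{\mathfrak s+|\tau'|}=\mu^{\mathfrak s+|\tau|}.$$
If $e$ ends at a leaf, expand $\dot Z^\mu$ as an $L^4(\Omega;H_N)$-valued function and use (3.1).

Put $B^\mu=\sum_eB_{\tau,e}^\mu$. For $\varphi\in\mathcal B_\lambda$, we have
$$\Pi^\lambda_\tau(\varphi)=\ell_\tau\int_\Lambda\varphi_0+\int_0^\lambda B^\mu(\varphi)\frac{d\mu}\mu, \tag{3.2}$$
where $\varphi_0$ is the restriction of $\varphi$ to the diagonal. A partition of unity in $z_\rho$ splits $\varphi$ into $O((\lambda/\mu)^{\mathfrak s})$ bounded multiples of elements of $\mathcal B_\mu$.

*Fluctuations.* The value of $B^\mu$ on each piece depends on the noise in a ball of radius $O(\mu)$. It is thus independent of all but boundedly many of the other values. Therefore
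$$\|B^\mu(\varphi)-\mathbb EB^\mu(\varphi)\|_{L^2}\lesssim\lambda^{\mathfrak s}\mu^{|\tau|}(\mu/\lambda)^{\mathfrak s/2}.$$
Since $|\tau|>-\mathfrak s/2$, this contributes $O(\lambda^{\mathfrak s+|\tau|})$ to (3.2).

*Expectation.* If $m$ is odd, the expectation vanishes, because each divergent block has an even number of leaves. Suppose that $m$ is even. Taylor's formula around the root gives
$$\varphi=\varphi_0(z_\rho)+\sum_{v,i}(x_{v,i}-x_{\rho,i})\varphi_{v,i}(z_\rho)+\varphi_2.$$
On the support of $B^\mu$ we have $\|\varphi_2\|_\mu\lesssim(\mu/\lambda)^2$, at the cost of increasing $r$.

In the stationary model, the first-order terms have zero expectation by the symmetry $x\mapsto-x$. The term of order zero gives $\gamma^\mu\int\varphi_0$, for some $\gamma^\mu\in E_\tau$ with $\|\gamma^\mu\|\lesssim\mu^{|\tau|}$.

The model on $\Lambda$ vanishes at negative times, and agrees with the stationary one for $t_\rho>n\mu^2$. The layer in between meets only a fraction $O((\mu/\lambda)^2)$ of the pieces. Hence
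$$\mathbb EB^\mu(\varphi)=\gamma^\mu\int_\Lambda\varphi_0+O\big(\lambda^{\mathfrak s}\mu^{|\tau|}(\mu/\lambda)^2\big).$$
As $|\tau|>-2$, the error contributes $O(\lambda^{\mathfrak s+|\tau|})$ to (3.2).

It remains to bound $\ell_\tau+\int_0^\lambda\gamma^\mu\,d\mu/\mu$. If $|\tau|>0$, then $\ell_\tau=0$ and the integral is $O(\lambda^{|\tau|})$. If $\tau$ is divergent, our choice of $c_\tau$ makes this expression equal to
$$-\int_\lambda^1\gamma^\mu\frac{d\mu}\mu+\mathbf 1_{\tau=\sigma_{n_0}}b_\varepsilon\,\mathrm{Id}.$$
This is again $O(\lambda^{|\tau|})$, because $|\tau|<0$ and $\sigma_{n_0}$ is straight.

*Differences.* The first step is bilinear and the other two are linear. The same induction therefore applies to differences, starting from the bounds on the differences of $\dot Z^\mu$ and $b_\varepsilon$ with $\kappa=\alpha_*-\alpha$. ∎

**Corollary 3.3.** The size $\mathcal K$ has moments of all orders, bounded uniformly in $N$ and $\varepsilon$. For some $\kappa>0$, the distance between the inputs with cut-offs $\varepsilon'\le\varepsilon$ is $O(\varepsilon^\kappa)$ in every $L^p$, uniformly in $N$.

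*Proof.* Trees without leaves are deterministic, and satisfy $[\Pi_\tau^\mu]_\mu\lesssim\mu^{|\tau|}$ because $\|G^\mu\|_{L^1}\lesssim\mu^2$.

For the other trees, apply Proposition 3.2 with some $\alpha'\in(\alpha,\alpha_*)$. This gains a positive power of $\mu$, which absorbs the loss in (A.1) for large $p$, as well as a sum over dyadic scales. Between dyadic scales, integrate $\dot\Pi=\sum_e B_e$.

For $h$, use $h^\mu=h^1+\int_\mu^1\dot Z^\nu\,d\nu/\nu$, the bound (3.1) and Sobolev embedding at scale $\nu$. The kernel of $Z_\varepsilon-Z^1$ is smooth and rapidly decaying, uniformly in $\varepsilon$, so $h^1$ causes no difficulty. Differences are treated in the same way. ∎

## 4 Link with the equation

Let $\Phi_\varepsilon$ be the classical solution of
$$L\Phi_\varepsilon=-(|\Phi_\varepsilon|^2-c_{\varepsilon,N})\Phi_\varepsilon+\varrho_\varepsilon*\xi,\qquad\Phi_\varepsilon(0)=Z_\varepsilon(0)+u_0.$$

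**Theorem 4.1.** For every $T>0$, $\alpha<\alpha_*$ and $p<\infty$,
$$\sup_{N,\varepsilon}\mathbb E\|\Phi_\varepsilon-Z_\varepsilon\|^p_{\mathcal C^\alpha}<\infty.$$
As $\varepsilon\to0$, the field $\Phi_\varepsilon-Z_\varepsilon$ converges in $L^p(\Omega;\mathcal C^\alpha)$, uniformly in $N$. The limit, denoted by $\Phi-Z$, does not depend on $\varrho$.

We first rewrite the equation scale by scale. We then prove an a priori bound and a stability estimate, from which the theorem follows. Until that last step, the input is deterministic and $H$ is an arbitrary Hilbert space.

### 4.1 The equation at scale $\mu$

Consider
$$L\Phi=(c-|\Phi|^2)\Phi+LZ,\qquad \Phi(0)=Z(0)+u_0.$$
It has a unique global smooth solution, by Picard iteration and the maximum principle for $|\Phi|^2$. Put
$$f=\mathcal F^0[\Phi],\qquad\phi^\mu=h^\mu+(G-G^\mu)f,\qquad\mathcal R^\mu=f-\mathcal F^\mu[\phi^\mu].$$
As $\mu\to0$, we have $\phi^\mu\to\Phi$ and $\mathcal R^\mu\to0$ uniformly.

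Since $\dot\phi^\mu=-\dot Z^\mu-\dot G^\mu f$, identity (2.3) shows that $X=(\phi,\mathcal R)$ satisfies
$$\begin{aligned}\phi^\mu&=h^\mu+(G-G^1)f^1+\int_\mu^1\dot G^\nu f^\nu\,\frac{d\nu}\nu,\qquad f^\nu:=\mathcal F^\nu[\phi^\nu]+\mathcal R^\nu,\\ \mathcal R^\mu&=\int_0^\mu\Big(\mathcal H^\nu[\phi^\nu]+D\mathcal F^\nu[\phi^\nu]\,\dot G^\nu\mathcal R^\nu\Big)\frac{d\nu}\nu.\end{aligned} \tag{4.1}$$
We write this system as $X=\mathcal M(X)$, and set
$$\|X\|=\sup_\mu\big(\mu^{-\alpha}\|\phi^\mu\|_\mu+[\mathcal R^\mu]_\mu\big).$$
This is finite for the classical solution, provided that $\mathcal K$ is finite.

We use three inequalities:
$$[Y]_{\lambda,t}\lesssim[Y]_{\mu,t}\quad(\mu\le\lambda),\qquad\|\dot G^\mu Y\|_{\mu,t}\lesssim\mu^2[Y]_{\mu,t},$$
$$\big[\Pi_\tau^\mu[\phi_1,\dots,\phi_q]\big]_{\mu,t}\lesssim[\Pi^\mu_\tau]_\mu\prod_j\|\phi_j\|_{\mu,t}. \tag{4.2}$$
The first follows from a partition of unity. The second holds with any number of derivatives on the left, since the derivatives of $\dot G^\mu(z-\cdot)$ are test functions supported in the past of $z$. It also holds for $G-G^1$, with $\mu=1$.

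For (4.2), the support of $\Pi^\mu_\tau$ shows that only times in $[0,t]$ matter. Extend the $\phi_j$ from these times by Whitney's linear extension operator, and apply Lemmas A.1 and 2.2. This requires $r$ to be sufficiently large compared with the order used in $[\Pi_\tau^\mu]_\mu$, which we assume from now on.

By (2.1), $|\tau|+q\alpha=3\alpha+(n-1)\delta$. Thus, when $\|X\|$ and $\mathcal K$ are bounded,
$$[f^\mu]_\mu\lesssim\mu^{3\alpha},\qquad[\mathcal H^\mu[\phi^\mu]]_\mu\lesssim\mu^\delta,\qquad[D\mathcal F^\mu[\phi^\mu]\psi]_\mu\lesssim\mu^{\delta-2}\|\psi\|_\mu. \tag{4.3}$$

Finally, splitting $G$ at scale $\mu$ gives the Schauder estimate
$$\|Gg\|_{\mathcal C^\alpha}\lesssim\sup_{\mu\text{ dyadic}}\mu^{-3\alpha+\delta/2}[g]_\mu. \tag{4.4}$$
Indeed, $[G^\mu g]_\mu\lesssim\mu^2[g]_\mu$ and $2+3\alpha=\alpha+\delta$.

### 4.2 An a priori bound

**Proposition 4.2.** There is $C$, independent of $H$, such that the classical solution satisfies $\|X\|\le C\mathcal K^C$.

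*Proof.* Let $\theta$ be a small constant, and define $\lambda_0$ by $\mathcal K\lambda_0^{1+\alpha}=\theta^5$. Then $\lambda_0\le\theta^5$. The function
$$\mathcal N(\lambda)=\lambda^{1+\alpha}\sup_{\mu\le\lambda}\mu^{-\alpha}\|\phi^\mu\|_\mu$$
is continuous and tends to zero with $\lambda$. We show that it stays below $\theta$ on $(0,\lambda_0]$.

*Step 1.* Suppose that $\lambda\le\lambda_0$ and $\mathcal N(\lambda)\le\theta$. For $\mu\le\lambda$, each leg is bounded by $\theta\lambda^{-1-\alpha}\mu^\alpha$. Trees without leaves have universal bounds. For the others, we use $\mathcal K\le\theta^5\lambda^{-(1+\alpha)m}$. Then (4.2) gives
$$[\Pi^\mu_\tau[\phi^\mu]]_\mu\lesssim\theta^j\lambda^{-3}(\mu/\lambda)^{3\alpha+(n-1)\delta},\qquad[D\Pi^\mu_\tau[\phi^\mu]\psi]_\mu\lesssim\theta^2\mu^{-2}(\mu/\lambda)^{n\delta}\|\psi\|_\mu,$$
with $j=3$ for $\tau=\mathsf V$ and $j=5$ otherwise.

The second equation in (4.1) now yields
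$$[\mathcal R^\mu]_\mu\lesssim\int_0^\mu\big(\theta^5\lambda^{-3}+\theta^2[\mathcal R^\nu]_\nu\big)(\nu/\lambda)^\delta\frac{d\nu}\nu.$$
For small $\theta$, this implies $[\mathcal R^\mu]_\mu\lesssim\theta^5\lambda^{-3}$. Hence
$$[f]_\mu\lesssim\theta^3\lambda^{-3}(\mu/\lambda)^{3\alpha},\qquad\big[f+\mathbf 1_\Lambda|\phi^\lambda|^2\phi^\lambda\big]_\lambda\lesssim\theta^5\lambda^{-3}. \tag{4.5}$$

*Step 2.* Suppose that $\mathcal N(\lambda)=\theta$ for some $\lambda\le\lambda_0$. Let $w=(G-G^\lambda)f$. This function is smooth for all times up to $T$, and vanishes for $t\le0$. The bound on $h$ and (4.5) give
$$\|\phi^\mu-w\|_\mu\lesssim\theta^3\lambda^{-1}(\mu/\lambda)^\alpha\qquad(\mu\le\lambda).$$
It follows that $\theta/2\le\lambda\|w\|_\lambda\le2\theta$.

Moreover, $Lw=k*f$ with $k=L(G-G^\lambda)$. The kernel $k$ is smooth at scale $\lambda$ and supported in $\{|z|\le\lambda,\ t\ge0\}$. Its integral is $1-\int G^\lambda\ge1/2$. By (4.5), $\|Lw\|_\lambda\lesssim\theta^3\lambda^{-3}$, with any number of derivatives.

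Apply the interior parabolic estimates [Kry96] to $\langle e,w\rangle$, for unit vectors $e\in H$. The $C^{1/2}$ estimate on backward cylinders of radius $\lambda/\theta$ bounds the oscillation of $w$, on backward cylinders of radius $2\lambda$, by
$$C\theta^{1/2}\big(\theta\lambda^{-1}+(\lambda/\theta)^2\theta^3\lambda^{-3}\big)\lesssim\theta^{3/2}\lambda^{-1}.$$
The interior estimates for derivatives then give $\lambda^{|j|}|\partial^jw|\lesssim\theta^{3/2}\lambda^{-1}$ for every multiindex $j\ne0$. Therefore $\sup|w|\ge\theta/(2\lambda)$.

Let $z$ be a point where $|w|$ is maximal. Then $\langle w,Lw\rangle(z)\ge0$. By the oscillation bound, $w$ does not vanish on the support of $k(z-\cdot)$, so this support lies in $\Lambda$. On it, $\phi^\lambda=w(z)+O(\theta^{3/2}\lambda^{-1})$. The second bound in (4.5) gives
$$Lw(z)=-\Big(\int k\Big)|w(z)|^2w(z)+O(\theta^{7/2}\lambda^{-3}).$$
Since $|w(z)|^3\ge\theta^3\lambda^{-3}/8$, we get $\langle w,Lw\rangle(z)<0$ for small $\theta$. This is a contradiction.

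*Step 3.* Step 1 therefore applies with $\lambda=\lambda_0$. It gives $[f]_\mu\lesssim\lambda_0^{-3}\mu^{3\alpha}$ for all $\mu\le1$, and hence the bound on $\phi$. It also bounds $\mathcal R^\mu$ for $\mu\le\lambda_0$. For larger $\mu$, use $\mathcal R^\mu=f-\mathcal F^\mu[\phi^\mu]$ and (4.2). ∎

### 4.3 Stability

**Proposition 4.3.** For each $M$ there is $C_M$, independent of $H$, with the following property. If $X=\mathcal M(X)$, and if $\mathcal K$, $\|X\|$ and $\|X'\|$ are at most $M$, then
$$\|X-X'\|\le C_M\|\mathcal M(X')-X'\|.$$

*Proof.* We first claim that, if $[Y]_{\mu,t}\le e^{Kt}$ for all $t\le T$, then
$$\|\dot G^\mu Y\|_{\mu,t}\le\omega_K(\mu)\mu^2e^{Kt},$$
where $\omega_K(\mu)$ is uniformly bounded and tends to zero as $K\to\infty$ for each $\mu$.

To see this, split $\dot G^\mu$ smoothly at a time lag of order $s$. The part with small lag tends to zero in every $C^j$ norm as $s\to0$, because $\dot G^\mu$ is smooth and vanishes at negative times. The other part gains a factor $e^{-Ks}$. The same argument applies to $G-G^1$.

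Define
$$\|\phi\|_{(K)}=\sup_{\mu,t}e^{-Kt}\mu^{-\alpha}\|\phi^\mu\|_{\mu,t},\qquad \|\mathcal R\|_{(K)}=\sup_{\mu,t}e^{-Kt}[\mathcal R^\mu]_{\mu,t}.$$
Let $(u,U)=X-X'$ and $(\bar u,\bar U)=\mathcal M(X)-\mathcal M(X')$. By (4.2), the power counting in (4.3), and dominated convergence with respect to $\nu^\delta\,d\nu/\nu$,
$$\|\bar u\|_{(K)}\le o(1)\big(\|u\|_{(K)}+\|U\|_{(K)}\big),\qquad\|\bar U\|_{(K)}\le A\|u\|_{(K)}+o(1)\|U\|_{(K)}.$$
Here $A\ge1$ depends only on $M$, and $o(1)\to0$ as $K\to\infty$, uniformly for fixed $M$.

For large $K$, the map $\mathcal M$ thus halves the distance between $X$ and $X'$ in the norm $\|u\|_{(K)}+(4A)^{-1}\|U\|_{(K)}$. This norm is equivalent to $\|\cdot\|$, and the claim follows from the triangle inequality. ∎

*Proof of Theorem 4.1.* We have $\Phi_\varepsilon-Z_\varepsilon=e^{t(\Delta-1)}u_0+Gf$. The moment bound follows from (4.4), Proposition 4.2 and Corollary 3.3.

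Consider two inputs of size at most $M$, with solutions $X$ and $X'$ and maps $\mathcal M$ and $\mathcal M'$. By (4.2), the quantity $\mathcal M(X')-X'=(\mathcal M-\mathcal M')(X')$ is bounded by a multiple of the distance between the inputs. By Proposition 4.3, so are $\|X-X'\|$ and $\sup_\mu\mu^{-3\alpha}[f-f']_\mu$.

Corollary 3.3 and (4.4) now show that $\Phi_\varepsilon-Z_\varepsilon$ is Cauchy in probability, uniformly in $N$, with a limit independent of $\varrho$. The moment bound upgrades this to convergence in $L^p$. ∎

## 5 Link with the mean-field equation

Let $\Psi_\varepsilon$ solve
$$L\Psi_\varepsilon=-\big(\mathbb E|\Psi_\varepsilon|^2-\mathbb E|Z_\varepsilon|^2+a\big)\Psi_\varepsilon+\varrho_\varepsilon*\xi,\qquad\Psi_\varepsilon(0)=Z_\varepsilon(0)+u_0, \tag{5.1}$$
with the same noise as $\Phi_\varepsilon$.

**Theorem 5.1.** Let $T>0$ and $\alpha<\alpha_*$. Equation (5.1) has a global Gaussian solution, and $\Psi_\varepsilon-Z_\varepsilon$ converges in every $L^p(\Omega;\mathcal C^\alpha)$ to a limit $\Psi-Z$. Writing $\Phi_0=\Phi$ and $\Psi_0=\Psi$, one has
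$$\lim_{A\to\infty}\ \sup_{N\ge1}\ \sup_{\varepsilon\in[0,1]}\ \mathbb P\Big(\|\Phi_\varepsilon-\Psi_\varepsilon\|_{\mathcal C^\alpha}>AN^{-1/2}\Big)=0.$$
Moreover, $\mathbb E\|\Phi-\Psi\|^p_{\mathcal C^\alpha}\to0$ as $N\to\infty$, for every $p<\infty$.

We first realise (5.1) as the equation of Section 4 in a larger Hilbert space. We then compare the two models by interpolation in $1/N$. The proof of the theorem closes the section.

### 5.1 The limiting input

Let $H_\infty=H_N\oplus L^2(\mathbb R\times\mathbb T^d)$, and define
$$\iota(x,g)=x+\big(\eta_1(g),\dots,\eta_N(g)\big).$$
This is an isometry from $H_\infty$ into $L^2(\Omega;H_N)$. By independence of the components,
$$\|\langle\iota y,\iota y'\rangle-\langle y,y'\rangle\|_{L^p}\lesssim N^{-1/2}|y||y'|. \tag{5.2}$$

We define a deterministic input on $H_\infty$, and mark its objects with a subscript $\infty$. Take $Z_\infty(z)$ and $Z^\mu_\infty(z)$ to be the periodisations of $Q_\varepsilon(z-\cdot)$ and $Q^\mu_\varepsilon(z-\cdot)$. Take as counterterms the constant terms in Proposition 3.1. They vanish on crossed trees, so they belong to the spaces $E_\sigma$.

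We have $\iota Z_\infty=Z_\varepsilon$, $\iota h_\infty=h$ and $c_\infty=\mathbb E|Z_\varepsilon|^2-a$. Since $\iota$ is a linear isometry, $\Psi_\varepsilon:=\iota\Phi_\infty$ is a global Gaussian solution of (5.1).

**Proposition 5.2.** The limiting input satisfies the bounds of Proposition 3.2 and Corollary 3.3.

*Proof.* Fix $\varepsilon$, $\mu$ and $\varphi$. Let $U_N$ be $\Pi^\mu_\tau(\varphi)$ or $B^\mu_{\tau,e}(\varphi)$. By Proposition 3.1 and Lemma 2.2, partitions containing a crossed block contribute $O(N^{-1/2})$ to $U_N$.

The squared norm of the remaining part is a sum of integrals of products of scalar products of the vectors $Z^\mu(z)$ and $\dot Z^\mu(z)$. By (5.2), we get $\|U_\infty\|^2=\lim_N\mathbb E\|U_N\|^2$, and likewise for differences. The bounds therefore follow from Proposition 3.2. Those on $h_\infty$ follow from (3.1). ∎

### 5.2 Interpolation in $1/N$

At fixed cut-off, (5.2) already gives a rate $N^{-1/2}$, with a constant that blows up as $\varepsilon\to0$. The next proposition removes this dependence.

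**Proposition 5.3.** Let $\varphi\in\mathcal B_\mu$, and let $U_N$ be $\Pi^\mu_\tau(\varphi)$ or $B^\mu_{\tau,e}(\varphi)$. For all $y_1,\dots,y_q\in H_\infty$,
$$\big\|U_N(\iota y_1,\dots,\iota y_q)-\iota\,U_\infty(y_1,\dots,y_q)\big\|_{L^p(\Omega;H_N)}\lesssim N^{-1/2}\mu^{\mathfrak s+|\tau|}\prod_j|y_j|,$$
uniformly in $\varepsilon$.

*Proof.* Assume that the $y_j=(x_j,g_j)$ are unit vectors, and call the difference $Y_N$. Propositions 3.2 and 5.2 give
$$\mathbb E|Y_N|^2\lesssim\mu^{2\mathfrak s+2|\tau|}\qquad\text{for all }N. \tag{5.3}$$
This settles the case $N\le q$.

Otherwise, we may define $Y_{N'}$ for every $N'>q$ by embedding the span of the $x_j$ isometrically into $H_{N'}$. By rotation invariance, $\mathbb E|Y_{N'}|^2$ does not depend on the embedding, and (5.3) holds for it.

Expand $\mathbb E|Y_{N'}|^2$ by Wick's formula in an orthonormal basis. Each covariance gives a factor $1/N'$, and each closed index loop gives a factor $N'$. Together with Proposition 3.1, this shows that $\mathbb E|Y_{N'}|^2$ is a Laurent polynomial in $N'$, whose degrees are bounded by some $J=J(\tau)$.

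Now fix $\varepsilon$. The vector $U_{N'}(\iota y_1,\dots,\iota y_q)$ is a finite sum of integrals of terms of the form
$$(\text{counterterms})\times\prod\langle\iota y,\iota y'\rangle\times\iota y''.$$
The vector $\iota U_\infty(y_1,\dots,y_q)$ is the same sum, with the limiting counterterms and with $\langle y,y'\rangle$ in place of $\langle\iota y,\iota y'\rangle$. By (5.2), $\mathbb E|Y_{N'}|^2\to0$ as $N'\to\infty$. Hence
$$\mathbb E|Y_{N'}|^2=\sum_{j=1}^Ja_j\,(N')^{-j}.$$

Evaluate this identity at $N'=q+1,\dots,q+J$, and invert the resulting Vandermonde system. By (5.3), we get $|a_j|\lesssim\mu^{2\mathfrak s+2|\tau|}$, with a constant independent of $\varepsilon$. This proves the claim for $p=2$. Hypercontractivity gives the other moments. ∎

*Proof of Theorem 5.1.* We solve the equation in $H_\infty$ on a time interval somewhat longer than $[0,T]$, so that Lemma A.1 can be used up to time $T$.

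By Propositions 4.2 and 5.2, $\|X_\infty\|$ is bounded uniformly in $\varepsilon$ and $N$, so (4.3) holds for $X_\infty$. By the smoothing property of $\dot G^\mu$, the bounds on $\phi^\mu_\infty$ and $\dot G^\mu\mathcal R^\mu_\infty$ hold with as many derivatives as we need. We may therefore increase $r$ in what follows.

As in the proof of Theorem 4.1, $f_\infty$ is Cauchy as $\varepsilon\to0$ for the norm $\sup_\mu\mu^{-3\alpha}[\,\cdot\,]_\mu$. Put $f_*=\iota f_\infty$, so that
$$\Psi_\varepsilon-Z_\varepsilon=e^{t(\Delta-1)}u_0+Gf_*.$$
The convergence of this field and uniform bounds on its moments follow from (A.1) and (4.4).

Set $X_*=(\phi_*,\mathcal R_*)=\iota X_\infty$. Then $\phi_*^\mu=h^\mu+(G-G^\mu)f_*$, and $\mathcal R_*$ is the image under $\iota$ of the integral in (4.1). Apply (A.1) to $f_*$ and to the integrand, with $p$ so large that the loss is at most $\mu^{-\delta/2}$. By (4.3), $\|X_*\|$ has uniformly bounded moments.

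We next show that $X_*$ almost solves the system with $N$ components. Define
$$e^\mu=\mathcal F^\mu[\phi_*^\mu]-\iota\,\mathcal F^\mu_\infty[\phi^\mu_\infty].$$
Let $\tilde e^\mu$ be the analogous difference for $\mathcal H^\mu[\phi^\mu]+D\mathcal F^\mu[\phi^\mu]\dot G^\mu\mathcal R^\mu$.

Expand the deterministic functions $\phi^\mu_\infty$ and $\dot G^\mu\mathcal R^\mu_\infty$ by Lemma A.1, and apply Proposition 5.3 to each term. The power counting is that of (4.3). Using (A.1) once more, we obtain
$$\big\|[e^\mu]_\mu\big\|_{L^p}\lesssim N^{-1/2}\mu^{3\alpha-\delta/2},\qquad\big\|[\tilde e^\mu]_\mu\big\|_{L^p}\lesssim N^{-1/2}\mu^{\delta/2}. \tag{5.4}$$

Since $X_\infty=\mathcal M_\infty(X_\infty)$ and $\iota$ commutes with the linear operations in (4.1),
$$\mathcal M(X_*)-X_*=\Big((G-G^1)e^1+\int_\mu^1\dot G^\nu e^\nu\frac{d\nu}\nu,\ \ \int_0^\mu\tilde e^\nu\frac{d\nu}\nu\Big).$$
By (5.4) and Minkowski's inequality, the norm of this expression is $O(N^{-1/2})$ in $L^p$.

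Let $X$ be the solution with $N$ components. The event on which $\mathcal K$, $\|X\|$ and $\|X_*\|$ are at most $M$ has probability at least $1-C/M$, uniformly in $N$ and $\varepsilon$. On this event, Proposition 4.3 applies. Hence $\sqrt N\|X-X_*\|$ is tight, uniformly in $N$ and $\varepsilon$.

Finally, for every $\mu$,
$$f-f_*=\mathcal F^\mu[\phi^\mu]-\mathcal F^\mu[\phi_*^\mu]+\mathcal R^\mu-\mathcal R_*^\mu+e^\mu.$$
We have $\Phi_\varepsilon-\Psi_\varepsilon=G(f-f_*)$. So (4.2) and (4.4), together with (5.4) for a slightly smaller loss, show that $\sqrt N\|\Phi_\varepsilon-\Psi_\varepsilon\|_{\mathcal C^\alpha}$ is uniformly tight. This bound passes to the limit $\varepsilon\to0$. The uniform moment bounds give the last assertion. ∎

## 6 Examples

### 6.1 The three-dimensional model

Take $d=3$ and $\beta=0$, so that $n_0=2$. Let $\mathsf C(z)=\mathbb E\langle Z^1(z),Z^1(0)\rangle$. The three divergent trees with one vertex contribute $(1+2/N)\mathsf C(0)$, and they Wick order the nonlinearity. Wick's formula for the trees with two vertices then gives
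$$c_{\varepsilon,N}=\mathbb E|Z_\varepsilon|^2-a+\frac2N\mathsf C(0)-\frac{6(N+2)}{N^2}\int G^1(z)\,\mathsf C(z)^2\,dz.$$
These are the usual counterterms, up to a finite shift. The last two terms diverge as $\varepsilon\to0$ at fixed $N$, and vanish as $N\to\infty$ at fixed $\varepsilon$. Theorems 4.1 and 5.1 show that the two limits can nevertheless be taken in either order.

### 6.2 The four-dimensional model

Take $d=4$ and $0<\beta\le1/2$. Then $n_0=\lfloor1/(2\beta)\rfloor$, so the number of divergent trees is unbounded as $\beta\downarrow0$. The limit (1.2) still needs only the first counterterm. If $a=0$ and $u_0=0$, then $\Psi=Z$, and the interacting field stays within $O_{\mathbb P}(N^{-1/2})$ of the free field.

### 6.3 Propagation of chaos

Suppose that all components of $u_0$ equal one fixed smooth function. The components $\Psi_i$ are then independent and identically distributed, with a law that does not depend on $N$.

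Let $\mathcal A$ be the event $\|\Phi-\Psi\|_{\mathcal C^\alpha}\le AN^{-1/2}$. It is invariant under permutations of the components. So, for every test function $\varphi$,
$$\mathbb E\big[\mathbf 1_{\mathcal A}\,(\Phi_1-\Psi_1)(\varphi)^2\big]=\mathbb E\big[\mathbf 1_{\mathcal A}\,|(\Phi-\Psi)(\varphi)|^2\big]\le C_\varphi A^2/N.$$
Any fixed number of components therefore converges to independent copies of the mean-field solution, at rate $N^{-1/2}$ in probability.

## Appendix A. Expansion of test functions

**Lemma A.1.** Fix $r$, $n$ and $C$. There are $r'$ and summable weights $w_j$ with the following property. For every $\mu\le1$ and every ball $D$ of radius $C\mu$, there are scalar functions $e_j$ of $n$ variables such that:

1. Each $e_j$ is a product of functions of one variable, each supported in the ball $2D$ and with norm $\|\cdot\|_\mu$ of order $r$ at most one.
2. Every Banach-valued function $\varphi$ with $\|\varphi\|_\mu\le1$ at order $r'$ can be written on $D^n$ as $\sum_ja_je_j$, with $|a_j|\le w_j$.

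Consequently, let $Y$ be a periodic Hilbert-valued random distribution supported within $O(\mu)$ of the diagonal. If $\|Y(\varphi)\|_{L^p}\le A\mu^{\mathfrak s}$ for all $\varphi\in\mathcal B_\mu$ at order $r$, then, at order $r'$,
$$\big\|[Y]_\mu\big\|_{L^p}\lesssim A\,\mu^{-\mathfrak s/p}. \tag{A.1}$$

*Proof.* Rescale to $\mu=1$. Multiply $\varphi$ by a product of cut-off functions, and expand it in Fourier series on a larger box. Integration by parts shows that the coefficients decay faster than any prescribed power once $r'$ is large, whatever the Banach space. Take for $e_j$ the exponentials, multiplied by cut-offs and normalised.

For (A.1), the supremum over test functions located in one ball is at most $\sum_jw_j|Y(e_j)|$. Its $L^p$ norm is $O(A\mu^{\mathfrak s})$. There are $O(\mu^{-\mathfrak s})$ balls to consider, and we bound the maximum of the $p$th powers by their sum. ∎
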